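\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\nr}{{\rm nr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\title[Noetherian rings of algebraic integers]
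{Hilbert's tenth problem for Noetherian rings of algebraic integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11U05; Secondary 11R04, 11G35, 13F07}

\begin{document}

\begin{abstract}
We prove a local-global principle for integral points in which finitely
many given primes are kept inert, and use it to embed every number field
in an algebraic extension whose ring of integers is Euclidean and admits
an algorithm for Hilbert's tenth problem. We also construct Dedekind
rings of algebraic integers in which $\Z$ is first-order definable but
not diophantine.
\end{abstract}

\maketitle

Hilbert's tenth problem is unsolvable over the ring of integers $\OO_K$
of every finite extension $K/\Q$. Is it unsolvable for every algebraic
extension $K/\Q$ such that $\OO_K$ is Noetherian? Theorem \ref{TH10}
shows that it is not. Section \ref{SOdd} depends only on
Section \ref{SInert} and Prop. \ref{PDed}.

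\section{Integral Points and Inert Primes}\label{SInert}

Number fields have finite degree and lie in a fixed algebraic closure
$\Qb$, and all primes are finite. A prime $\fp$ of a number field $k$ is
{\em inert} in $k'/k$ if $\fp\OO_{k'}$ is prime; we allow $k' = k$.
A {\em variety} over $k$ is a geometrically integral closed subscheme of
some $\A^r_k$. A point over an algebraic extension of $k$, or of a
completion $k_\fp$, is {\em integral} if its coordinates are.

Extending work of {\sc Cantor} and {\sc Roquette} \cite{CR},
{\sc Rumely} \cite{Ru} showed that a variety has an integral point over
$\Qb$ if it has one over each $\overline{k}_\fp$.
{\sc Moret-Bailly} \cite{MB2}, and later {\sc Green}, {\sc Pop} and
{\sc Roquette} \cite{GPR}, proved that finitely many primes can be made
to split completely in the field generated by the point. In this section
we will show that they can also be kept inert. We use three known results.

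\begin{enumerate}
\item[(A)] ({\sc Moret-Bailly} \cite[Th\'eor\`eme 1.3]{MB2})
Let $S$ be a finite, possibly empty, set of primes of $k$. Let $\cX$ be
an irreducible scheme which is separated, of finite type and surjective
over the ring $R$ of $S$-integers, with $\cX_k$ geometrically
irreducible. For $\fp \in S$ let $\Omega_\fp$ be a nonempty open set of
smooth points in $\cX(k_\fp)$. Then $\cX_k$ has a closed point $P$ whose
closure in $\cX$ is finite over $R$, such that each $\fp \in S$ splits
completely in $k(P)$ and all $k_\fp$-points above $P$ lie in $\Omega_\fp$.
\item[(B)] ({\sc Kleiman} and {\sc Altman} \cite{KA})
On a smooth, geometrically irreducible, quasi-projective $k$-scheme of
positive dimension, every finite set of closed points lies on a smooth,
geometrically irreducible curve defined over $k$.
\item[(C)] Let $\fm$ be a modulus of a function field in one variable
over a finite field. Then every ray class modulo $\fm$ of sufficiently
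large degree contains a prime divisor. This is {\sc Dirichlet}'s theorem
in the form given by {\sc Weil}'s bounds; see \cite[Chapter 9]{Ro}.
\end{enumerate}

\begin{prop}\label{PCurve}
Let $C$ be a smooth, projective, geometrically irreducible curve over
$k$, and let $x_1, \ldots, x_r \in k(C)$. Call a point of $C$ integral if
all $x_i$ are regular there and take integral values. Let $S \ne \emptyset$
be a finite set of primes of $k$. Assume that $C$ has an integral closed
point, and an integral $k_\fp$-point for each $\fp \in S$.
\begin{enumerate}
\item There is a $d \ge 1$ such that, for all large $m$, the curve $C$
has an integral closed point $Q$ of degree $md$ for which every
$\fp \in S$ is inert in $k(Q)/k$.
\item If $C$ has an integral $k$-rational point, we may take $d = 1$.
\end{enumerate}
\end{prop}

\begin{proof}
We first contract the fibres above $S$ to irreducible curves; the
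technique for doing this is the one used in \cite{MB1}. Then we choose a
single closed point on each of these fibres and lift.

{\em Step 1.}
Choose a regular projective flat model $\cC$ of $C$ over $\OO_k$ on which
$(1:x_1:\ldots:x_r)$ extends to a morphism $\phi: \cC \lra \PP^r_{\OO_k}$
(see \cite[\S\S 8.3, 9.2]{Liu}). Since $\cC$ is regular, the given
$k_\fp$-point reduces to a smooth rational point of the fibre $\cC_\fp$.
The component $\Gamma_\fp$ through this point therefore has multiplicity
$1$ and is geometrically irreducible. Let $B$ be the union of the inverse
image under $\phi$ of the hyperplane at infinity and of all components of
the fibres $\cC_\fp$, $\fp \in S$, other than the $\Gamma_\fp$. A closed
point of $C$ whose closure misses $B$ is integral.

The open set $U = \cC \setminus B$ meets every fibre: above $S$ it
contains the reductions of the local points, and elsewhere those of the
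integral closed point. Applying (A) to $U$ with no local conditions, we
find a horizontal prime divisor $D$ on $\cC$ which is contained in $U$.
Let $d$ be its degree over $\OO_k$. In case (2) we use the given rational
point as the local point for all $\fp \in S$, and take its closure for
$D$; then $d = 1$.

{\em Step 2.}
The scheme $D$ is the spectrum of an order in a number field, so it is
affine and $\Pic D$ is finite. The exact sequences
$$ 0 \lra \OO_\cC((j-1)D) \lra \OO_\cC(jD) \lra \OO_\cC(jD)|_D \lra 0 $$
give surjections $H^1(\cC,\OO_\cC((j-1)D)) \lra H^1(\cC,\OO_\cC(jD))$ of
finitely generated $\OO_k$-modules. These are bijective for large $j$,
and then every section of $\OO_\cC(jD)|_D$ lifts to $\cC$. Take such a
$j$ divisible by $\#\Pic D$, and lift a generator to a section $g$ of
$\OO_\cC(jD)$. The sections $1$ and $g$ have no common zero. They define
a morphism $\cC \lra \PP^1_{\OO_k}$ under which $\infty$ pulls back to
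$jD$. Let
$$ \cC \stackrel{\pi}{\lra} \cC' \lra \PP^1_{\OO_k} $$
be its {\sc Stein} factorization; $\cC'$ is a normal projective model of
$C$. The points of $D$ are isolated in their fibres over $\PP^1_{\OO_k}$,
so by {\sc Zariski}'s main theorem $\pi$ is an isomorphism over a
neighbourhood of $\pi(D)$. We may thus regard $D$ as a Cartier divisor on
$\cC'$. The sheaf $\cL = \OO_{\cC'}(D)$ is ample, because $\cL^j$ is the
pullback of $\OO(1)$ under a finite morphism. Let $Z$ be the closed set
$\pi(B)$ with its reduced structure. It is disjoint from $D$, so the
section $1$ of $\cL^m$ vanishes nowhere on $Z$.

Let $Y_\fp$ be the fibre of $\cC'$ above $\fp \in S$. The components of
$\cC_\fp$ other than $\Gamma_\fp$ miss $D$; they map to the affine line
and are therefore contracted by $\pi$. The component $\Gamma_\fp$ meets
$D$, so $\pi$ is an isomorphism at its generic point. As a Cartier
divisor on a normal surface, $Y_\fp$ has no isolated or embedded points.
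Hence $Y_\fp$ is an integral curve, birational to $\Gamma_\fp$. Its
function field $F$ has constant field $\OO_k/\fp$, the scheme
$Z \cap Y_\fp$ is finite, and $\cL$ has degree $d$ on $Y_\fp$ by flatness.

{\em Step 3.}
We claim that, for all large $m$, there is a section $s_\fp$ of $\cL^m$
on $Y_\fp$ which restricts to $1$ on $Z \cap Y_\fp$, and whose zero
scheme is one reduced closed point $y_\fp$ of degree $md$.

Let $\Sigma$ consist of the points of $Z \cap Y_\fp$ and the singular
points of $Y_\fp$. By the Chinese remainder theorem, $\cL|_{Y_\fp}$ has a
rational section $e$ which is a generator at each point of $\Sigma$ and
restricts to $1$ on the scheme $Z \cap Y_\fp$. Its divisor $\Delta$ is a
divisor of $F$ of degree $d$, prime to $\Sigma$. Choose a modulus $\fm$
of $F$, supported on the places above $\Sigma$, such that every
$u \equiv 1 \bmod \fm$ is a unit in the local rings of $Y_\fp$ at
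$\Sigma$ and restricts to $1$ on $Z \cap Y_\fp$. Any sufficiently large
$\fm$ will do, since these local rings have nonzero conductors. By (C),
for large $m$ there are a prime divisor $y_\fp$ not above $\Sigma$ and a
function $u \equiv 1 \bmod \fm$ with $y_\fp = m\Delta + (u)$. The section
$s_\fp = ue^m$ has the required properties.

{\em Step 4.}
The section $1$ on $Z$ and the sections $s_\fp$ agree on the
scheme-theoretic intersections. They glue to a section of $\cL^m$ on the
closed subscheme $Z \cup \bigcup_{\fp \in S} Y_\fp$, which does not
depend on $m$. By {\sc Serre}'s vanishing theorem, this section lifts to
some $s \in H^0(\cC',\cL^m)$ if $m$ is large. Let $\cQ$ be the zero
scheme of $s$.

Fix $\fp \in S$. As $s$ is not a zero divisor on $Y_\fp$, the scheme
$\cQ$ is flat over the localization $\OO_{k,(\fp)}$. It is also proper
with finite fibres over this ring, so it is the spectrum of a finite free
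$\OO_{k,(\fp)}$-algebra $A$. Now $A/\fp A$ is the residue field of
$y_\fp$. Therefore $A$ is a discrete valuation ring of rank $md$ with
maximal ideal $\fp A$. This says that the generic fibre of $\cQ$ is a
single closed point $Q$ of degree $md$, and that $\fp$ is inert in
$k(Q)$. Finally, $\cQ$ misses $Z$, so the closure of $Q$ in $\cC$ misses
$B$, and $Q$ is integral.
\end{proof}

The case of arbitrary dimension follows:

\begin{thm}\label{TInert}
Let $V$ be a variety of positive dimension over $k$, and let
$S \ne \emptyset$ be a finite set of primes of $k$. Assume that $V$ has a
smooth integral point over $k_\fp$ for each $\fp \in S$, and an integral
point over $\overline{k}_\fq$ for each $\fq \notin S$. Then $V$ has a
smooth integral point over a finite extension $k'/k$ in which every
$\fp \in S$ is inert.
\end{thm}

\begin{proof}
Apply (A) to the closure of $V$ in affine space over the $S$-integers,
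taking for $\Omega_\fp$ the set of smooth integral points. We obtain a
smooth integral closed point $P$ of $V$ such that the primes in $S$ split
completely in $k(P)$. By (B), $P$ lies on a smooth geometrically
irreducible curve $C^\circ$ in the smooth locus of $V$. The projective
model $C$ of $C^\circ$, with the coordinate functions of $V$, satisfies
the assumptions of Prop. \ref{PCurve}. The set $C \setminus C^\circ$ is
finite, so the point $Q$ found there lies on $C^\circ$ once $m$ is large.
Take $k' = k(Q)$.
\end{proof}

\section{A Euclidean Ring of Integers}\label{SEuc}

Every ideal of a number field becomes principal in the union of its class
field tower. If the tower is infinite, however, the ring of integers of
this union is not Noetherian, because principal primes split completely
in the Hilbert class field. In this section we will use
Theorem \ref{TInert} to construct extensions in which all ideals become
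principal while each prime decomposes only finitely often.

An {\em inert tower} consists of number fields
$k_0 \subseteq k_1 \subseteq \ldots$ and finite sets
$T_0 \subseteq T_1 \subseteq \ldots$ of rational primes, whose union is
the set of all primes, such that every prime of $k_n$ above $T_n$ is
inert in $k_{n+1}/k_n$. Such a prime is then inert in $k_m/k_n$ for all
$m \ge n$. We put $K = \bigcup k_n$. For a prime $\fP$ of $K$, we let
$K_\fP$ denote the union of the completions of the $k_n$ at $\fP$.
The following observation is classical.

\begin{prop}\label{PDed}
If $K$ is the union of an inert tower, then $\OO_K$ is a Dedekind ring.
If $\fp$ is a prime of $k_n$ above $T_n$, then $\fP = \fp\OO_K$ is prime,
and $K_\fP$ is contained in the maximal unramified extension
$k_{n,\fp}^\nr$ of $k_{n,\fp}$.
\end{prop}

\begin{proof}
The second claim follows from the definition. A nonzero ideal $I$ of
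$\OO_K$ contains a positive integer $a$; choose $n$ such that $T_n$
contains the prime factors of $a$. For $m \ge n$, all ideals of
$\OO_{k_m}$ dividing $a$ are extended from $\OO_{k_n}$. Thus
$I \cap \OO_{k_m} = \fa\OO_{k_m}$ with $\fa = I \cap \OO_{k_n}$, and
$I = \fa\OO_K$ is invertible.
\end{proof}

Given a number field $k_0$, we now construct a particular inert tower.
Let $W_0, W_1, \ldots$ be a list of all varieties over $\Qb$, and put
$T_{-1} = \emptyset$. Suppose that $k_n$ and $T_{n-1}$ are known. Choose
a smooth point $y \in W_n(\Qb)$ and a finite Galois extension $M_n/k_n$
over which $W_n$ is defined. Let $T_n$ consist of $T_{n-1}$, the primes
$p \le n$, the primes $p$ above which $y$ is not integral, and one prime
that splits completely in $M_n/\Q$. Let $S_n$ be the set of primes of
$k_n$ above $T_n$. We distinguish three cases.
\begin{enumerate}
\item[i)] $W_n$ is not defined over $k_n$. Put $k_{n+1} = k_n$, and let
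$W_n'$ be the intersection of the $\sigma W_n$ for
$\sigma \in \Gal(M_n/k_n)$.
\item[ii)] $W_n$ is defined over $k_n$, and for some $\fp \in S_n$ it has
no smooth integral point over $k_{n,\fp}^\nr$. Put $k_{n+1} = k_n$, and
let $W_n'$ be the singular locus of $W_n$.
\item[iii)] In the remaining case, let $k_{n+1}/k_n$ be a finite
extension in which all primes in $S_n$ are inert and over which $W_n$ has
a smooth integral point.
\end{enumerate}

We have to check that the extension in iii) exists. The point $y$ is
integral outside $T_n$. If $W_n = \{y\}$, then $y$ is rational over $k_n$
and integral at $S_n$ as well, and $k_{n+1} = k_n$ will do. Otherwise
choose $f$ such that, for each $\fp \in S_n$, the variety $W_n$ has a
smooth integral point over the unramified extension of degree $f$ of
$k_{n,\fp}$. Adjoin to $k_n$ a root of a monic polynomial in
$\OO_{k_n}[X]$ of degree $f$ which is irreducible modulo every
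$\fp \in S_n$. The primes in $S_n$ are inert in the resulting field, and
Theorem \ref{TInert} applies to $W_n$, this field, and the primes above
$S_n$.

For the rest of this section and the next, $K$ is the union of this tower.

\begin{prop}\label{PCases}
In case {\rm iii)}, $W_n$ has a smooth $\OO_K$-point. In cases {\rm i)}
and {\rm ii)}, $W_n'$ is a proper closed subset of $W_n$ containing all
$\OO_K$-points of $W_n$. Case {\rm i)} does not occur if $W_n$ is defined
over $K$.
\end{prop}

\begin{proof}
Some prime in $S_n$ splits completely in $M_n/k_n$ and is inert in
$K/k_n$; hence $K \cap M_n = k_n$. This proves the last claim. It also
shows that every $\sigma \in \Gal(M_n/k_n)$ extends to an automorphism of
$\Qb$ fixing $K$, so that the $K$-points of $W_n$ lie on all
$\sigma W_n$. In case i) we have $\sigma W_n \ne W_n$ for some $\sigma$,
and so $W_n' \ne W_n$. In case ii), a smooth $\OO_K$-point would give a
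smooth integral point over $k_{n,\fp}^\nr$ by Prop. \ref{PDed}, which is
impossible. The claim in case iii) holds by construction.
\end{proof}

\begin{thm}\label{TLG}
The ring $\OO_K$ is a Dedekind ring. A variety over $K$ has a smooth
$\OO_K$-point if and only if it has a smooth integral point over $K_\fP$
for every prime $\fP$.
\end{thm}

\begin{proof}
The first claim is Prop. \ref{PDed}. Suppose that $W_n$ is defined over
$K$ and has such local points. Case i) is excluded by Prop. \ref{PCases}
and case ii) by Prop. \ref{PDed}, so we are in case iii). The converse is
clear.
\end{proof}

For $b \in \OO_K \setminus \{0\}$, let $\Omega(b)$ be the number of prime
ideal factors of $b\OO_K$, counted with multiplicity.

\begin{cor}\label{CEuc}
The ring $\OO_K$ is Euclidean with respect to $\Omega$. In particular, it
is a principal ideal domain.
\end{cor}

\begin{proof}
Let $a, b \in \OO_K$ with $b \ne 0$, and consider the curve
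\begin{equation}\label{EE}
  v(a - qb) = b
\end{equation}
in the $(q,v)$-plane. It is smooth and geometrically irreducible, being
isomorphic to the $v$-line with $0$ removed. If
$\ord_\fP a \le \ord_\fP b$, then $(0,b/a)$ is an integral point over
$K_\fP$; otherwise $(1,b/(a-b))$ is one. By Theorem \ref{TLG} there is a
$q \in \OO_K$ such that $a - qb$ divides $b$. If $b \nmid a$, then
$a - qb$ is a proper divisor of $b$, and $\Omega(a-qb) < \Omega(b)$.
\end{proof}

\noindent{\bf Example.}
Take $k = \Q(\sqrt{-23}\,)$, $a = \frac12(1+\sqrt{-23}\,)$ and $b = 2$.
The curve \eqref{EE} has integral points over all completions of $k$.
If $(q,v)$ is an integral point over $k'$, then $a - qb$ generates the
ideal $(a,b)\OO_{k'}$. The class of $(a,b)$ in $k$ has order $3$, and
taking norms we find $3 \mid (k':k)$. Thus the factor $d$ in
Prop. \ref{PCurve} cannot be omitted.

\section{Hilbert's Tenth Problem}\label{SH10}

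{\sc Koymans} and {\sc Pagano} \cite{KP}, and {\sc Alp\"oge},
{\sc Bhargava}, {\sc Ho} and {\sc Shnidman} \cite{ABHS}, have shown that
$\Z$ is diophantine over the ring of integers of every number field. By
{\sc Matiyasevich}'s theorem, no algorithm decides the solvability of
polynomial equations over such a ring. The same is known for many
infinite extensions; see {\sc Mazur}, {\sc Rubin} and {\sc Shlapentokh}
\cite{MRS1}.

In the other direction, {\sc Rumely} \cite{Ru} gave an algorithm for the
ring of all algebraic integers, and {\sc van den Dries} \cite{vdD}
decided its whole first-order theory. Their methods extend to other
large rings of algebraic integers; see {\sc Jarden} and {\sc Razon}
\cite{JR} and the survey of {\sc Darni\`ere} \cite{Da}. As far as we
know, none of the rings of algebraic integers for which an algorithm has
been found is Noetherian. {\sc Ershov}'s wonderful extensions of $\Q$
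\cite{Er2} do combine a local-global principle with one distinguished
discrete valuation for each $p$, but they are transcendental.

We fix an effective presentation of $\Qb$. We will use the standard
algorithms for number fields and algebraic sets, such as those for
irreducible components and singular loci (see \cite[Chapter 19]{FJ}),
together with the following case of the theorem of {\sc Ax},
{\sc Kochen} and {\sc Ershov} (see \cite{Er1,AJ}).
\begin{enumerate}
\item[(D)] The theory of Henselian valued fields of characteristic $0$
whose residue field is algebraically closed of characteristic $p$, and
whose value group is a $\Z$-group in which the value of $p$ is the least
positive element, is complete.
\end{enumerate}
These axioms can be listed effectively, and $\Q_p^\nr$ satisfies them.
Hence the first-order theory of its valuation ring $R_p$ is decidable,
uniformly in $p$.

\begin{thm}\label{TH10}
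Every number field $k_0$ has an algebraic extension $K$ with the
following properties:
\begin{enumerate}
\item the ring $\OO_K$ of all algebraic integers in $K$ is Euclidean;
\item there is an algorithm which decides whether a finite system of
polynomial equations with coefficients in $\Qb$ has a solution in $\OO_K$.
\end{enumerate}
\end{thm}

\begin{proof}
By Corollary \ref{CEuc}, (1) holds for the field of Section \ref{SEuc}.
We first show that its construction can be carried out by an algorithm.
The list $W_0, W_1, \ldots$ is obtained by running through all finite
systems of equations and computing the components of their zero sets.
The data $y$, $M_n$ and $T_n$ are found by searching. We can test whether
case i) holds by comparing $W_n$ with its conjugates.

Assume that $W_n$ is defined over $k_n$ and has codimension $c$. Choose
generators of its ideal with coefficients in $\OO_{k_n}$. For
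$p \in T_n$, the $\OO_{k_n}$-algebra
$\Lambda_p = \OO_{k_n} \otimes_\Z R_p$ is a finite product of the
valuation rings of the fields $k_{n,\fp}^\nr$ with $\fp \mid p$, and each
such $\fp$ occurs. Hence $W_n$ has smooth integral points over all these
fields if and only if it has a point in $\Lambda_p$ at which no nonzero
element of $\Lambda_p$ annihilates all $c \times c$ minors of the
Jacobian matrix. An integral basis of $k_n$ turns this condition into a
first-order sentence about $R_p$ without parameters, and we can decide it
by (D). Thus we can distinguish between ii) and iii). In case iii) we
know that a suitable field $k_{n+1}$ and a suitable point exist. Each
candidate can be tested, so a search will find one. In the other two
cases we can compute $W_n'$.

Now let a system of equations be given. We proceed by induction on the
dimension of its zero set, as {\sc Rumely} does. If this set is empty,
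the answer is no. Otherwise we locate each of its components in the list,
say as $W_n$, and run the construction through step $n$. If case iii)
occurs for some component, the answer is yes. If not, Prop. \ref{PCases}
allows us to replace each component $W_n$ by $W_n'$ without losing any
$\OO_K$-point. This lowers the dimension, so the procedure terminates.
\end{proof}

Applied to the equation $x = \alpha$, the algorithm decides whether a
given $\alpha \in \Qb$ lies in $\OO_K$. Thus $\OO_K$ is a computable ring.

\begin{cor}
For this field $K$, the set $\Z$ is not diophantine over $\OO_K$, and
Hilbert's tenth problem is solvable over $K$.
\end{cor}

\begin{proof}
The first claim follows from {\sc Matiyasevich}'s theorem. For the second
it suffices, after clearing denominators, to express $x \ne 0$ by an
equation over $\OO_K$. We use a well-known device (cf. \cite{DL}):
$x \ne 0$ if and only if $xz = (2y-1)(3y-1)$ has a solution
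$y, z \in \OO_K$. In fact, the right hand side is never $0$. Conversely,
a nonzero $x$ divides some $2^i b$ with $b \in \Z$ odd, and we can choose
$y \in \Z$ with $3y \equiv 1 \bmod 2^i$ and $2y \equiv 1 \bmod b$.
\end{proof}

\section{Extensions of Odd Degree}\label{SOdd}

{\sc Mazur}, {\sc Rubin} and {\sc Shlapentokh} \cite{MRS2} found a single
first-order formula which defines $\Z$ in $\OO_K$ for a large class of
infinite extensions $K/\Q$. In view of \cite{KP,ABHS} one might hope that
$\Z$ is even diophantine over these rings, at least when they are
Noetherian. We will see that this is false. Recall that a subset of
$\OO_K$ is {\em diophantine} if it is the set of first coordinates of the
$\OO_K$-points of an affine algebraic set defined over $K$.

\begin{thm}\label{TOdd}
Let $k_0$ be a number field and $N \ge 1$. There is an algebraic
extension $K/k_0$ such that
\begin{enumerate}
\item $\OO_K$ is a Dedekind ring;
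\item every finite subextension of $K/k_0$ has degree prime to $N$;
\item every infinite diophantine subset of $\OO_K$ contains elements of
arbitrarily large degree over $\Q$.
\end{enumerate}
In particular, $\Z$ is not diophantine over $\OO_K$.
\end{thm}

\begin{proof}
Consider the triples $(W,P,P')$ in which $W$ is a variety over $\Qb$, and
$P$, $P'$ are smooth integral points of $W$ with $x_1(P) \ne x_1(P')$.
List them in such a way that each triple occurs infinitely often. Let
$T_n$ be the set of primes $p \le n+2$.

If the $n$-th triple is not defined over $k_n$, put $k_{n+1} = k_n$.
Otherwise use (B) to choose a smooth geometrically irreducible curve
$C^\circ \subseteq W$ over $k_n$ through $P$ and $P'$. The function $x_1$
is not constant on $C^\circ$; let $\delta$ be its degree. Part (2) of
Prop. \ref{PCurve} gives an integral point $Q \in C^\circ(\Qb)$ whose
degree $m$ over $k_n$ is prime to $N$ and exceeds $n\delta$, and such that
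all primes above $T_n$ are inert in $k_n(Q)/k_n$. Put $k_{n+1} = k_n(Q)$.
Note that $x_1(Q)$ has degree at least $m/\delta > n$ over $k_n$.

The union $K$ of this inert tower satisfies (1) by Prop. \ref{PDed}, and
(2) by construction. Let $X$ be an algebraic set for which
$x_1(X(\OO_K))$ is infinite. Then $x_1$ is not constant on some component
$W$ of the Zariski closure of $X(\OO_K)$ over $\Qb$. The $\OO_K$-points
are dense in $W$. Hence $W$ is defined over $K$ and contains two smooth
$\OO_K$-points $P$, $P'$ with $x_1(P) \ne x_1(P')$. The triple $(W,P,P')$
is defined over $k_n$ for all large $n$ and occurs infinitely often in
our list. The corresponding points $Q$ lie in $X(\OO_K)$, and this
proves (3).
\end{proof}

The formula in the next proposition, and the idea of counting generators
of unit groups, are taken from \cite{MRS2}. We include a proof of the
case we need.

\begin{prop}\label{PDef}
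Let $K/\Q$ be an algebraic extension all of whose finite subextensions
have odd degree. Let $R$ be the set of all $x \in \OO_K$ such that, for
every unit $\varepsilon$ of $\OO_K$, there is a unit $\eta$ of $\OO_K$
with
$$ \eta \equiv 1 + (\varepsilon-1)x \bmod (\varepsilon-1)^2. $$
Then $R = \Z$.
\end{prop}

\begin{proof}
Clearly $1 \in R$, and taking quotients of units we see that $R$ is an
additive group. Let $x, y \in R$. If $\eta$ solves the congruence for
$(\varepsilon,x)$ and $\eta'$ solves it for $(\eta,y)$, then $\eta'$
solves it for $(\varepsilon,xy)$, because $\varepsilon - 1$ divides
$\eta - 1$. Thus $R$ is a ring.

Assume that $x \in R \setminus \Z$. Then $F = \Q(x)$ has odd degree
$r \ge 3$, and $c\OO_F \subseteq \Z[x] \subseteq R$ for some integer
$c \ge 1$. Choose a unit $\varepsilon \ne 1$ of $F$ with
$\varepsilon \equiv 1 \bmod 4c$. The group $E$ of units of $F$ congruent
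to $1$ modulo $\varepsilon - 1$ is free of rank at most $r-1$, and
$$ \lambda: E \lra \OO_F/2c\OO_F, \qquad
   \lambda(u) = \frac{u-1}{\varepsilon-1}, $$
is a homomorphism. Let $y \in c\OO_F$, and let $\eta$ solve the
congruence for $(\varepsilon,y)$. Then $m = (F(\eta):F)$ is odd, and
$$ N_{F(\eta)/F}\,\eta \equiv 1 + (\varepsilon-1)my
   \bmod (\varepsilon-1)^2. $$
Since $my \equiv y \bmod 2c$, the image of $\lambda$ contains
$c\OO_F/2c\OO_F \simeq (\Z/2\Z)^r$. This is impossible for an abelian
group with $r-1$ generators.
\end{proof}

\begin{cor}
There is an algebraic extension $K/\Q$ such that $\OO_K$ is a Dedekind
ring in which $\Z$ is first-order definable but not diophantine.
\end{cor}

\begin{proof}
Take $k_0 = \Q$ and $N = 2$ in Theorem \ref{TOdd}, and apply
Prop. \ref{PDef}.
\end{proof}

\noindent{\bf Example.}
If we do not ask for a Dedekind ring, we can take for $K$ the fixed field
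of any $2$-Sylow subgroup of $\Gal(\Qb/\Q)$. Prop. \ref{PDef} applies to
this field. If $(W,P,P')$ is defined over a number field $k \subset K$,
then the proof of Theorem \ref{TOdd} gives integral points $Q$ on $W$ of
odd degree over $k$ for which $x_1(Q)$ has arbitrarily large degree. The
Sylow subgroup fixes one of the conjugates of $Q$ over $k$, since their
number is odd. Hence property (3) holds for $K$.

\begin{rem}
Two questions remain open here: whether the full first-order theory of
the ring in Theorem \ref{TH10} is decidable, and whether the field in
Theorem \ref{TOdd} can be chosen, for $N > 1$, so that Hilbert's tenth
problem over $\OO_K$ is solvable.
\end{rem}

\end{document}
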